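\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hp}{\widehat{\varphi}}
\begin{document}
\title{On the Chow ring of the powers\\ of certain hyper-K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
The subject of this paper is a common extension of two conjectures stated by Voisin in \cite{V}. Varieties are defined over $\C$, and Chow groups have rational coefficients. For a projective hyper-K\"ahler variety $Y$, let
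$$R(Y^m)\subset CH(Y^m)$$
be the subalgebra generated by the classes
$$pr_i^*c_1(L),\ L\in Pic\,Y,\qquad pr_i^*c_k(T_Y),\qquad pr_{ij}^*\Delta_Y,$$
and let $b=b_2(Y)-\rho(Y)\geq2$ be the rank of the transcendental lattice.

The Beauville--Voisin conjecture \cite{B}, \cite{V} predicts that $R(Y)$ injects into cohomology. For a $K3$ surface $S$ this is proved in \cite{BV}, and the second conjecture of \cite{V} asks for the same property of all the rings $R(S^m)$. Both are contained in the following statement.

\begin{conj}\label{conj}
For any projective hyper-K\"ahler variety $Y$ and any $m$, the cycle class map is injective on $R(Y^m)$.
\end{conj}

Let $S^{[n]}$ be the Hilbert scheme of $n$ points on a projective $K3$ surface $S$, and let $F$ be the variety of lines of a smooth cubic fourfold $X$.

\begin{theo}\label{voisin} (Voisin \cite{V})
Conjecture \ref{conj} is true when $m=1$ and $Y=S^{[n]}$ with $n\leq 2b+4$, when $m=1$ and $Y=F$, and when $m\leq2b+1$ and $Y=S$.
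\end{theo}

Fu and Tian \cite{FT} extended the first case to $n<(b+1)(b+2)$. Maulik and Negu\c{t} \cite{MN} treated, for all $n$, the subring of $CH(S^{[n]})$ generated by divisors and tautological classes, without the Chern classes of the tangent bundle. Yin \cite{Y} proved that the conjecture for all powers of $S$ is equivalent to the finite-dimensionality of the motive of $S$ in the sense of Kimura \cite{K}. Fu, Laterveer and Vial proved the case of $F\times F$ for $X$ very general \cite{FLV1}, and the analogues for the powers of $X$ of the results on $S^m$ \cite{FLV2}.

We show that the range $m\leq 2b+1$, known for the surface, holds for both kinds of varieties in Theorem \ref{voisin}, whatever their dimension.

\begin{theo}\label{main}
1) For every projective $K3$ surface $S$ and every $n$, Conjecture \ref{conj} is true for $Y=S^{[n]}$ and $m\leq 2b+1$.

2) For every smooth cubic fourfold, Conjecture \ref{conj} is true for $Y=F$ and $m\leq2b+1$.
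\end{theo}

For very general $S$ and $X$, the bounds are $m\leq43$ and $m\leq45$. The next result shows that no further value of $m$ can be reached without proving Kimura's conjecture for $S$ or $X$.

\begin{theo}\label{sharp}
Let $Y=S^{[n]}$ with $n\geq1$ (resp. $Y=F$), and fix any $m\geq2b+2$. Then Conjecture \ref{conj} is true for $Y^m$ if and only if the motive of $S$ (resp. $X$) is finite-dimensional.
\end{theo}

We do not prove this finite-dimensionality, which is open in general.

As in \cite{V} and \cite{Y}, we encode cycles by polynomials in the scalar products of vectors of a $b$-dimensional quadratic space. The only obstruction to injectivity then comes from the Gram determinants of size $b+1$. For large $n$, the number of vectors is much larger than $b$, so one has to know which polynomials occur. We obtain them from a Gaussian expression for the integrals of the universal classes, proved with the recursion of Ellingsrud, G\"ottsche and Lehn \cite{EGL}. (That these integrals, taken in cohomology, depend only on Mukai pairings is due to Markman \cite{M2} and Oberdieck \cite{O}.) A positivity argument shows that the polynomials attached to one copy of $Y$ are determined by their restriction to a plane. The main step is then to separate the contributions of the various diagonals of $Y^m$, using only one dimension for each group of equal points.

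Section 1 contains this algebraic argument and the proofs for $S^{[n]}$. Section 2 treats $F$.

\section{Case of the powers of a Hilbert scheme}
Let $o\in CH_0(S)$ be the canonical $0$-cycle of \cite{BV}, let $Y=S^{[n]}$, and let $\cI$ be the universal ideal sheaf on $Y\times S$. The tautological classes of $Y$ are the classes
$$pr_{Y*}(ch_k(\cI)\cdot pr_S^*\gamma),\qquad \gamma\in\Q[S]\oplus CH^1(S)\oplus\Q o .$$
Along with Theorem \ref{main}, 1), we prove that they can be added to the generators, at the cost of one value of $m$.

\begin{theo}\label{taut}
For every $n$ and $m\leq2b$, the cycle class map is injective on the subalgebra of $CH(Y^m)$ generated by $R(Y^m)$ and the tautological classes of the factors.
\end{theo}

We begin with a statement of linear algebra. Let $g=(g_{ij})_{i,j\geq1}$ be a symmetric matrix of indeterminates, and let $W=\bigoplus_{i\geq1}\C$. If $V$ is a quadratic space and $t=(t_i)\in V\otimes W$, we write $g(t)=(\la t_i,t_j\ra)$. For $\alpha,\beta\in W$ we put
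$$\alpha\beta=(\alpha_i\beta_j+\alpha_j\beta_i).$$
These are the matrices $g(t)$ when $V$ is a hyperbolic plane.

Let $A(z)=\sum A_{2k}z^{2k}$ and $B(z)=\sum B_{2k+1}z^{2k+1}$ be an even and an odd power series with indeterminate coefficients, and let $x$ be one more indeterminate. We define polynomials $\Sigma_{ij}$ in $x$ and the $A_k,B_k$ by
\begin{equation}\label{sigma}
\Sigma(z,z')=\sum_{i,j\geq1}\Sigma_{ij}z^{i-1}z'^{j-1}
=e^{x(z+z')}\,\frac{A(z)B(z')+B(z)A(z')}{z+z'},
\end{equation}
and we put $\Sigma(g)=\sum\Sigma_{ij}g_{ij}$. The coefficient in $\Sigma(g)^e$ of a monomial in $x$ and the $A_k,B_k$ is a polynomial of degree $e$ in $g$. Let $\cD'_e\subset\Q[g]$ be the span of these coefficients, and let $\cD_e\subset\cD'_e$ be the span of those obtained with $x=0$. We put $\cD=\bigoplus\cD_e$ and $\cD'=\bigoplus\cD'_e$. By the binomial formula,
\begin{equation}\label{coalg}
D\in\cD\ \Longrightarrow\ D(g+g')\in\cD\otimes\cD,
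\end{equation}
and the same holds for $\cD'$.

For $m$ elements $t^1,\ldots,t^m$ of $V\otimes W$, we use indeterminates $g^{kl}_{ij}=g^{lk}_{ji}$ which stand for $\la t^k_i,t^l_j\ra$. For $I\subset\{1,\ldots,m\}$, the matrix $g^I=\sum_{k,l\in I}g^{kl}$ stands for $g(\sum_{k\in I}t^k)$. Let $\cE_m$ be the span of the products
\begin{equation}\label{prod}
\prod_{J\in\pi}D_J(g^J),\qquad D_J\in\cD,
\end{equation}
where $\pi$ runs over the partitions of $\{1,\ldots,m\}$. We define $\cE'_m$ in the same way from $\cD'$. Both spaces are graded by the degree.

\begin{prop}\label{linalg}
Let $V$ be a nondegenerate complex quadratic space of dimension $b\geq2$. Assume that $\Phi\in\cE_m$ with $m\leq2b+1$, or that $\Phi\in\cE'_m$ with $m\leq2b$. If $\Phi$ vanishes on $(V\otimes W)^m$, then $\Phi=0$.
\end{prop}

The proof uses the following two properties, which we establish afterwards.

\begin{lemm}\label{plane}
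1) If $D\in\cD'\otimes\C$ and $D(\alpha\beta)=0$ for all $\alpha,\beta\in W$, then $D=0$.

2) A cubic form in $g$ whose first derivatives lie in $\cD_2\otimes\C$ belongs to $\cD_3\otimes\C$.
\end{lemm}

{\bf Proof of Proposition \ref{linalg}.} A monomial in the $g^{kl}_{ij}$ defines a graph on $\{1,\ldots,m\}$, with one edge $kl$ for each factor. Loops and multiple edges are allowed. The {\it type} of the monomial is the set $\mu$ of pairs $(I,e_I)$, where $I$ is a connected component and $e_I$ is its number of edges. Let $\Phi_\mu$ be the part of $\Phi$ of type $\mu$.

A product (\ref{prod}) contributes to $\Phi_\mu$ only if each component $I$ of $\mu$ lies in some $J\in\pi$. Its contribution does not change if we replace $g^J$ by $\sum_{I\subset J}g^I$. By (\ref{coalg}), there is thus a tensor
$$G_\mu\in\bigotimes_I\cD_{e_I}\qquad\Big({\rm resp.}\ \bigotimes_I\cD'_{e_I}\Big)$$
such that $\Phi_\mu$ is the part of type $\mu$ of $G_\mu((g^I)_I)$.

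Assume that $\Phi\neq0$. We say that $\mu$ occurs if $\Phi_\mu\neq0$. The {\it support} of $\mu$ is the union of its components with at least two vertices. Let $U$ be maximal among the supports of the types which occur. We choose pairs
$$(I_1,d_1),\ldots,(I_s,d_s),\qquad U=I_1\sqcup\ldots\sqcup I_s,$$
one after the other. Among the types which occur, have support $U$ and contain the first $a-1$ pairs, we take for $(I_a,d_a)$ a further component in $U$ with the largest possible number of edges. Then $d_1\geq\ldots\geq d_s$, $d_a\geq|I_a|-1$, and $s\leq b$. We pick a vertex $c_a$ in each $I_a$, and positive integers $\delta_k$, $k\in U$, such that
\begin{equation}\label{degrees}
\delta_{c_a}=d_a=\sum_{k\in I_a\setminus\{c_a\}}\delta_k .
\end{equation}

For $k\in U$, we substitute $t^k=\xi_k\otimes w_k$ in $\Phi$, with $\xi_k\in V$ isotropic, and we keep the part of degree $\delta_k$ in $w_k\in W$. The other $t^k$ remain arbitrary. In a graph which survives, a vertex $k\in U$ carries no loop and has valency $\delta_k>0$. By maximality of $U$, the support of this graph is $U$. The component of $c_1$ has at most $d_1$ edges, and $c_1$ has valency $d_1$. So this component is a star centered at $c_1$, that is, all its edges contain $c_1$. More generally, if $(I_1,d_1),\ldots,(I_{a-1},d_{a-1})$ are components of the graph, then the component of $c_a$ is a star centered at $c_a$.

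In the first two cases below, we integrate each $\xi_k$ against a measure, chosen so that the following holds:
\begin{itemize}
\item[(*)] a star centered at $c_a$ and disjoint from $I_1,\ldots,I_{a-1}$ has nonzero integral if and only if its set of vertices is $I_a$.
\end{itemize}
Granting (*), induction on $a$ shows that the result is a nonzero constant times the part of degrees $(\delta_k)$ of
$$\sum_\mu G_\mu\big(w_{c_1}w'_1,\ldots,w_{c_s}w'_s,(g(t^k))_{k\notin U}\big),
\qquad w'_a=\sum_{k\in I_a\setminus\{c_a\}}w_k .$$
The sum is over the types containing all the $(I_a,d_a)$, and these are distinguished by their degrees in the $t^k$, $k\notin U$. Each term is a partial polarization of $G_\mu(\alpha_1\beta_1,\ldots,\alpha_s\beta_s,(g(t^k)))$, and one of the $G_\mu$ is nonzero. By Lemma \ref{plane}, 1), the result is nonzero, which is a contradiction.

Let $\epsilon_1,\ldots,\epsilon_b$ be an orthonormal basis of $V$. For $2\leq a\leq b$, let $\nu_a$ be the law of the isotropic vector $\epsilon_a+\sqrt{-1}\,\omega$, where $\omega$ is uniformly distributed on the unit sphere of the real span of $\epsilon_1,\ldots,\epsilon_{a-1}$. For $\delta>0$, consider
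\begin{equation}\label{zonal}
\int\la\xi,\xi'\ra^{\delta}\,d\nu_a(\xi').
\end{equation}
On the complex span of $\epsilon_1,\ldots,\epsilon_{a-1}$, this is an $O(a-1)$-invariant form of degree $\delta$ in $\xi$, so it vanishes on isotropic vectors. On the support of $\nu_a$, it is the mean value of $(1-\la\omega,\omega'\ra)^\delta$, which is a positive constant.

\medskip
{\it First case: $s<b$.} We use $\nu_{a+1}$ for the vertices of $I_a$. By the properties of (\ref{zonal}), a star centered at $c_a$ has zero integral if it meets some $I_{a'}$ with $a'>a$. If it is contained in $I_a$, it fills $I_a$ by (\ref{degrees}), and its integral is positive. This gives (*).

\medskip
When $s=b$, all the $I_a$ have two elements, except possibly one which has three.

\medskip
{\it Second case: $s=b$ and $(|I_1|,d_1,d_2)\neq(3,2,1)$.} We use $\nu_a$ for the vertices of $I_a$ when $a\geq3$. Let $\xi_+,\xi_-$ be an isotropic basis of $\C\epsilon_1\oplus\C\epsilon_2$ with $\la\xi_+,\xi_-\ra=1$. For $k\in I_1\cup I_2$, we use the measure with mass $1$ at $\xi_+$ and mass $\varepsilon_k=\pm1$ at $\xi_-$. A star contained in $I_1\cup I_2$ has nonzero integral exactly when the product of the signs of its vertices is $+1$.

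We take the degrees so that some $l\in I_1\setminus\{c_1\}$ has $\delta_l=d_1-|I_1|+2$. The third vertex of $I_1$, if there is one, then has degree $1$. We give it the sign $+1$, and we put $\varepsilon_{c_1}=\varepsilon_l=-1$. On $I_2$ all the signs are $+1$, except when $|I_1|=3$ and $d_2=1$, in which case both are $-1$. The products over $I_1$ and over $I_2$ are $+1$. To get (*), it remains to see that a star centered at $c_1$, contained in $I_1\cup I_2$ and with product $+1$, has $I_1$ as its set of vertices.

If the signs on $I_2$ are $+1$, the star contains $l$. When $|I_1|=2$, there is no other vertex. When $|I_1|=3$, there is exactly one other vertex, of degree $1$, and it lies in $I_1$ because $d_2\geq2$.

If the signs on $I_2$ are $-1$, we have $d_1\geq3$. A star containing $l$ has exactly one other vertex, which has sign $+1$ and so lies in $I_1$. A star not containing $l$ must use the three vertices of degree $1$, and its product is $-1$. This gives (*).

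\medskip
{\it Third case: $s=b$ and $(|I_1|,d_1,d_2)=(3,2,1)$.} Now $m=2b+1$, so that $\Phi\in\cE_m$. Moreover $U=\{1,\ldots,m\}$ and $d_a=1$ for $a\geq2$. We use a different substitution. For $k\in I_a$ with $a\geq3$, we put $t^k=\epsilon_a\otimes w_k$ and keep the part linear in $w_k$. The five other $t^k$ are taken in $(\C\xi_+\oplus\C\xi_-)\otimes W$. Each $I_a$, $a\geq3$, is then a component with one edge of every surviving graph.

For a pair $\{i,j\}\subset I_1\cup I_2$, consider the type formed by these $I_a$, by $\{i,j\}$ with one edge, and by the three remaining vertices with two edges. Evaluating its tensor at the $w_k$, we get $G_{ij}\in\cD_2\otimes\cD_1\otimes\C$, which we write as a trilinear form $G_{ij}(g,g';g'')$, symmetric in $g,g'$. We fix the $w_k$ so that $G_{ij}\neq0$ for $\{i,j\}=I_2$.

Name the five vertices $c,i,j,k,l$ in any order, and substitute for them
$$\xi_+\otimes\alpha,\quad \xi_+\otimes\alpha',\quad \xi_-\otimes\beta_1,\quad \xi_-\otimes\beta_2,\quad \xi_-\otimes\beta_3 .$$
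The part of degrees $(2,1,1,1,1)$ gives
$$G_{ij}(\alpha\beta_2,\alpha\beta_3;\alpha'\beta_1)+G_{ik}(\alpha\beta_1,\alpha\beta_3;\alpha'\beta_2)+G_{il}(\alpha\beta_1,\alpha\beta_2;\alpha'\beta_3)=0 .$$
Exchanging $c$ and $l$ and using Lemma \ref{plane}, 1), we get $G_{il}=G_{ic}$. So all the $G_{ij}$ are equal to the same $G\neq0$, and
\begin{equation}\label{G}
G(\alpha\beta,\alpha\beta;\alpha'\beta)=0 .
\end{equation}

By (\ref{G}), the $1$-form $G(g,g;dg)$ on $Sym^2W$ pulls back to zero under $(\alpha,\beta)\mapsto\alpha\beta$. Its differential is a $2$-form $\Omega_g$ depending linearly on $g$, and $\Omega_{\alpha\beta}$ vanishes on $\alpha W+\beta W$. So does $\Omega_{\alpha(\alpha+\beta)}$, hence also $\Omega_{\alpha\alpha}$. Since the $\alpha\alpha$ span $Sym^2W$, every $\Omega_g$ vanishes on every subspace $\beta W$. But $\bigwedge^2Sym^2W$ is an irreducible representation of $GL(W)$, so it is spanned by the spaces $\bigwedge^2(\beta W)$. Thus $\Omega=0$.

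It follows that $G(g,g;dg)=dD$, where $D=\frac13G(g,g;g)$. The derivatives of $D$ lie in $\cD_2\otimes\C$, so $D\in\cD_3\otimes\C$ by Lemma \ref{plane}, 2). By (\ref{G}) we have $D(\alpha\beta)=0$. Hence $D=0$ and $G=0$, which is a contradiction.
\cqfd

{\bf Proof of Lemma \ref{plane}.} 1) We may assume that $D$ is homogeneous with rational coefficients. Then $D=\ell(\Sigma(g)^e)$, where $\ell$ is a linear form on $\Q[x,A_k,B_k]$ which vanishes on all but finitely many monomials. For a partition $M$ of $\{1,\ldots,2e\}$ into pairs, and a subset $J$ with $e$ elements, define the following polynomials in $z_1,\ldots,z_{2e}$:
$$c_M=\ell\Big(\prod_{\{i,j\}\in M}\Sigma(z_i,z_j)\Big),\qquad
\gamma_J=\ell\Big(e^{x\sum z_i}\prod_{i\in J}A(z_i)\prod_{j\notin J}B(z_j)\Big).$$
We write $M\sim J$ when each pair of $M$ has exactly one element in $J$. Polarizing the identity $D(\alpha\beta)=0$ gives the first of the following equalities, and (\ref{sigma}) gives the second:
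$$\sum_{M\sim J}c_M=0\ \ \mbox{for all $J$},\qquad
c_M\prod_{\{i,j\}\in M}(z_i+z_j)=\sum_{J\sim M}\gamma_J\ \ \mbox{for all $M$}.$$
Therefore
$$\sum_Mc_M^2\prod_{\{i,j\}\in M}(z_i+z_j)=\sum_J\gamma_J\sum_{M\sim J}c_M=0 .$$
Taking the $z_i$ real and positive, we get $c_M=0$. So $\ell$ kills all products of $e$ entries $\Sigma_{ij}$, and $D=0$.

2) Put $x=0$, and let $\mathcal J$ be the ideal of polynomial relations between the $\Sigma_{ij}$. We view its elements as differential operators with constant coefficients in $g$. Then $\cD_e$ is the space of forms of degree $e$ killed by $\mathcal J_e$. (Everything is graded by the sum of the indices, with finite-dimensional pieces.) By (\ref{sigma}), the $\Sigma_{ij}$ have the same linear span as the products $A_{2k}B_{2l+1}$. The relations between these products are generated by the $2\times2$ minors. Hence $\mathcal J_3$ is spanned by multiples of elements of $\mathcal J_2$, and the assertion follows.
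\cqfd

We now return to $Y=S^{[n]}$. The cycle $o$ splits the Chow motive of $S$ as $\h^0\oplus\h^2\oplus\h^4$. Let
$$\Lambda=\h^0\oplus\h^2(1)\oplus\h^4(2)=N\oplus T,$$
endowed with the Mukai pairing. Here $T$ is the transcendental motive, and $N=\Q\mathbf 1\oplus NS(S)_\Q\oplus\Q p$ is an ordinary quadratic space, in which $\mathbf 1$ and $p$ are isotropic and $\la\mathbf 1,p\ra=-1$. We ignore Tate twists from now on.

A cycle on $Y\times S^k$ can be seen as a class on $Y$ with values in $\Lambda^{\otimes k}$. Such classes can be multiplied, contracted by the pairing, and pushed forward to $S^k$. We denote the last operation by $\int_Y$. We write identities between these classes as if $\Lambda$ were a quadratic vector space, by pairing them with indeterminate vectors $\varphi_i$, whose components in $T$ are denoted by $t_i$. A power series in the $\varphi_i$ thus stands for the family of its coefficients, which are cycles on powers of $S$. For example, $\la t_1,t_2\ra$ stands for the transcendental part of $\Delta_S$. Taking cohomology classes amounts to evaluating the series on $H^*(S,\C)$.

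Since Chow motives form a rigid tensor category, every computation made of products, permutations and contractions is valid in this setting, the trace of the identity of $\Lambda$ being $24$. What we may not use is the vanishing of the Gram determinants of size $b+1$ on $T$. It means that $\bigwedge^{b+1}T=0$, and is equivalent to the finite-dimensionality of the motive of $S$ \cite{K}, \cite{Y}.

Write $ch(\cI)\cdot(1+o)=\sum_{i\geq0}u_i$, where $u_i$ is the $\Lambda$-valued class on $Y$ whose components along $\h^0,\h^2,\h^4$ have codimensions $i,i+1,i+2$ in $Y\times S$. We put $u(z)=\sum u_iz^i$. The first term is the Mukai vector
$$u_0=v=\mathbf 1+(1-n)p,\qquad \la v,v\ra=2n-2 .$$
By Grothendieck--Riemann--Roch, the Chern character of the relative complex $-R\mathcal{H}om(\cI^1,\cI^2)$ on $Y\times Y$ is $\sum(-1)^i\la u^1_i,u^2_j\ra$. Restricting to the diagonal, we get
\begin{equation}\label{chT}
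ch_k(T_Y)=\sum_{i+j=k}(-1)^i\la u_i,u_j\ra,\qquad k\geq1 .
\end{equation}
By \cite{M1}, Theorem 1, the class $\Delta_Y\in CH(Y\times Y)$ is the $2n$-th Chern class of the same complex. It is therefore a polynomial in the $\la u^1_i,u^2_j\ra$. Finally, the divisor classes of $Y$ are the $\la u_1,\lambda\ra$ with $\lambda\in N\cap v^\perp$.

Let us now regard $u_1,u_2,\ldots$ as indeterminate vectors, keeping $u_0=v$. A polynomial $f(u)$, possibly with values in some $\Lambda^{\otimes k}$, will be called {\it invariant} if it does not change when $u(z)$ is replaced by $e^{az}u(z)$. The above expressions of Chern classes and divisors are invariant. For a polynomial $\varphi(y)=\sum_{i\geq0}\varphi_iy^i/i!$, we put $u(\varphi)=\sum\la u_i,\varphi_i\ra$, and we expand
$$\varphi\big(r(w+w^{-1})\big)=\hp_0+\sum_{k\geq1}\hp_k\,(w^k+w^{-k}).$$
We define a linear form $\E_v$ on polynomials in $u$, depending on the parameter $r$, by its generating series
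\begin{equation}\label{gauss}
\E_v\,e^{u(\varphi)}=\exp\Big(\la v,\hp_0\ra-\frac12\sum_{k\geq1}k\,\la\hp_k,\hp_k\ra\Big).
\end{equation}
This is a formal Gaussian integral. Up to sign, its covariance is the one which governs the fluctuations of random Hermitian matrices \cite{J}. We denote by $[r^k]$ the coefficient of $r^k$.

\begin{prop}\label{wick}
For every $n\geq0$ and every invariant polynomial $f$, we have, modulo rational equivalence,
$$\int_{S^{[n]}}f(u)=(-1)^n\,[r^{2n}]\,\E_vf .$$
\end{prop}

We first deduce the theorems from this formula. The case $n=1$ is in \cite{V} and \cite{Y}, so we assume that $n\geq2$. Then $N=\Q v\oplus(N\cap v^\perp)$. Let $\partial$ be the derivative with respect to $\varphi_1$ in the direction $v/\la v,v\ra$, and let $\tau$ be the derivative along the translations $\varphi(y)\mapsto\varphi(y+a)$. Our generating series depend on $\varphi_0$ only through the factor $e^{\la v,\varphi_0\ra}$, which we omit. For $P\in R(Y)$, written as a polynomial in the classes (\ref{chT}) and $\la u_1,\lambda\ra$, we put
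$$\Psi_P(\varphi)=(-1)^n[r^{2n}]\,\E_v\big(Pe^{u(\varphi)}\big).$$

\begin{lemm}\label{shape}
$\Psi_P$ is a finite sum of products $a\cdot D(g(\varphi))$. Here $D\in\cD$, $g(\varphi)=(\la\varphi_i,\varphi_j\ra)_{i,j\geq1}$, and $a$ is a polynomial in the $N$-components of the $\varphi_i$ such that $\partial a=0$.
\end{lemm}

{\bf Proof.} Write $e^{rz(w+w^{-1})}=\sum\beta_k(z)w^k$. The series $\beta_k$ has the parity of $k$, and $k\beta_k=rz(\beta_{k-1}-\beta_{k+1})$. The exponent in (\ref{gauss}) is $\sum M_i\la v,\varphi_i\ra+\frac12\sum C_{ij}\la\varphi_i,\varphi_j\ra$, where
$$\sum M_iz^i=\beta_0(z),\qquad \sum_{i,j\geq1}C_{ij}z^iz'^j=-\sum_{k\geq1}k\beta_k(z)\beta_k(z').$$
Using the recurrence, we get a telescoping sum:
$$(z+z')\sum C_{ij}z^{i-1}z'^{j-1}=-r\big(\beta_0(z)\beta_1(z')+\beta_1(z)\beta_0(z')\big).$$
Let $L=(\delta_{i,j+1})_{i,j\geq1}$ be the matrix of multiplication by $z$. The last identity reads $LC+CL^t=AB^t+BA^t$, where $A$ and $B$ are the columns of coefficients of an even and an odd series.

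Let $s=(s_k)$ consist of finitely many indeterminates, with $s_k=0$ for $k$ odd, and put $Q_{ij}=(-1)^is_{i+j}$ for $i,j\geq1$. By (\ref{chT}),
$$\frac12\sum s_k\,ch_k(T_Y)=\frac12\sum Q_{ij}\la u_i,u_j\ra+\sum s_k\la v,u_k\ra .$$
Put $K=1-CQ$. Wick's formula, which involves only contractions, gives
\begin{equation}\label{tilt}
\E_v\,e^{\frac12\sum s_kch_k+u(\varphi)}
=c\,\exp\Big(\sum M'_i\la v,\varphi_i\ra+\frac12\sum C'_{ij}\la\varphi_i,\varphi_j\ra\Big),
\end{equation}
where $c$ is a scalar series in $r$ and $s$, and
$$M'=K^{-1}(M+Cs),\qquad C'=K^{-1}C=C(K^t)^{-1}.$$

The matrices $C$ and $Q$ preserve the parity of the indices. Hence $M'_1=0$. Moreover $QL+L^tQ=0$, so that
$$K(LC'+C'L^t)K^t=KLC+CL^tK^t=LC+CL^t .$$
(This is the classical stability of the displacement rank \cite{KKM}.) Thus $C'$ is the specialization of (\ref{sigma}) given by $x=0$ and the series $K^{-1}A$, $K^{-1}B$. So the coefficients of $C'(g)^e$ with respect to $r$ and $s$ lie in $\cD_e$.

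Inserting a divisor $\la u_1,\lambda\ra$ amounts to differentiating (\ref{tilt}) with respect to $\varphi_1$ in the direction $\lambda\in N\cap v^\perp$. Such derivatives multiply (\ref{tilt}) by polynomials in the $\la\lambda,\varphi_j\ra$, which are killed by $\partial$. We conclude by taking coefficients in $r$ and $s$.
\cqfd

{\bf Proof of Theorem \ref{main}, 1) and of Theorem \ref{taut}.} Following \cite{M2}, we normalize $u$ by
$$\overline u(z)=e^{-\chi z}u(z),\qquad \chi=\frac{\la u_1,v\ra}{\la v,v\ra}.$$
The $\overline u_i$ are invariant polynomials. To a cycle $Z\in CH(Y^m)$ we attach the series
$$\Theta_Z(\varphi^1,\ldots,\varphi^m)=\int_{Y^m}Z\cdot\exp\sum_k\overline u^k(\varphi^k).$$
It determines $Z$. Indeed, on $Y$ the divisor $\chi$ is of the form $\la u_1,\lambda\ra=\la\overline u_1,\lambda\ra$ with $\lambda\in N\cap v^\perp$. So the classes $u_i$ are polynomials in the $\overline u_j$. If $\Theta_Z=0$, Markman's expression for $\Delta_Y$ then shows that $Z=(\Delta_{Y^m})_*Z=0$.

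Since $\partial e^{u(\varphi)}=\chi e^{u(\varphi)}$, Proposition \ref{wick} gives, for $P\in R(Y)$,
\begin{equation}\label{gauge}
\Theta_P=\sum_{j\geq0}\frac{(-1)^j}{j!}\,\tau^j\partial^j\,\Psi_P .
\end{equation}
As $\Delta_Y^2=\Delta_*c_{2n}(T_Y)$, the ring $R(Y^m)$ is spanned by the exterior products $\prod_{J\in\pi}\Delta_{J*}P_J$, where $P_J\in R(Y)$ and $\Delta_J:Y\rightarrow Y^J$ is the diagonal map. The series attached to such a product is
\begin{equation}\label{series}
\prod_{J\in\pi}\Theta_{P_J}\Big(\sum_{k\in J}\varphi^k\Big).
\end{equation}

Let $Z\in R(Y^m)$ be cohomologous to $0$. Write it as a sum of such products, and let $\Psi$ be the corresponding sum of the series (\ref{series}), with each $\Theta_{P_J}$ replaced by $\Psi_{P_J}$. Then $\Theta_Z$ is obtained by applying to $\Psi$ the operator of (\ref{gauge}) in each variable $\varphi^k$. By Lemma \ref{shape},
$$\Psi=\sum_aa\cdot\Phi_a\big(\la\varphi^k_i,\varphi^l_j\ra\big),\qquad\Phi_a\in\cE_m,$$
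where the $a$ are linearly independent polynomials in the $N$-components, killed by each of the $m$ operators $\partial$.

Assume that the $\Phi_a$ are not all zero. Let $e$ be their largest degree, and let $\Phi_{a,e}$ be their parts of degree $e$. The part of $\Psi$ of degree $2e$ in the $t^k_i$ is
$$\sum_aa\cdot\Phi_{a,e}\big(\la t^k_i,t^l_j\ra\big),$$
and it is killed by the operators $\partial$. As $\partial$ and $\tau$ preserve the degree in the $t^k_i$, it is also the part of degree $2e$ of $\Theta_Z$. So it vanishes in cohomology. By Proposition \ref{linalg}, applied to $V=H^2(S,\C)_{tr}$, all the $\Phi_{a,e}$ are zero, which is absurd. Hence $\Psi=0$, $\Theta_Z=0$ and $Z=0$. This proves Theorem \ref{main}, 1).

For Theorem \ref{taut}, consider the span of the products $a\cdot D(g(t))$, where $D\in\cD'$ and $a$ is any polynomial in the $N$-components. It contains the $\Psi_P$, by Lemma \ref{shape} and (\ref{coalg}). It is stable under derivatives in the directions of $N$. It is also stable under $\tau$, which acts on $\Sigma(g(t))$ as $\partial/\partial x$. So it contains the $\Theta_P$. The tautological classes are polynomials in the $N$-components of the $\overline u_i$, and multiplying $P$ by such a component differentiates $\Theta_P$ in a direction of $N$. By (\ref{series}), for $Z$ in the ring of Theorem \ref{taut}, we thus have $\Theta_Z=\sum a\cdot\Phi_a(\la t^k_i,t^l_j\ra)$, with independent $a$ and with $\Phi_a\in\cE'_m$. If $[Z]=0$ and $m\leq2b$, Proposition \ref{linalg} gives $Z=0$.
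\cqfd

{\bf Proof of Theorem \ref{sharp} for $S^{[n]}$.} For $Z\in R(Y^m)$, we have seen that $\Theta_Z$ is a polynomial in the $N$-components and the $\la t^k_i,t^l_j\ra$. If $[Z]=0$, the second fundamental theorem for the orthogonal group shows that this polynomial lies in the ideal generated by the Gram determinants of size $b+1$. If moreover $\bigwedge^{b+1}T=0$, we get $\Theta_Z=0$ and $Z=0$, as in \cite{Y}.

Conversely, assume the conjecture for some $m\geq2b+2$. Since pull-back by a projection is injective, it holds for $m=2b+2$. Let $h$ be an ample class, and put $\kappa=h^{2n-2}$ and $o_Y=h^{2n}/\deg h^{2n}$. Let $(D_i)$, $(D'_i)$ be bases of $CH^1(Y)$ which are dual for the form $\int_Y\kappa DD'$. The class
$$\gamma=\Delta_*\kappa-\kappa\times o_Y-o_Y\times\kappa-\sum_i\kappa D_i\times\kappa D'_i\in R(Y^2)$$
has its cohomology class in the tensor square of the $b$-dimensional space $\kappa H^2(Y,\Q)_{tr}$. Hence $\det(pr_{i,b+1+j}^*\gamma)_{1\leq i,j\leq b+1}$ is cohomologous to $0$, and so is $0$.

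The series $\Theta_P$ have no term of odd degree in $t$. Therefore
$$\int_{Y^2}\gamma\,\la u^1_1,t\ra\la u^2_1,t'\ra=\int_Y\kappa\,\la u_1,t\ra\la u_1,t'\ra=c\,\la t,t'\ra,$$
where $c\neq0$ by the hard Lefschetz theorem. Integrating the determinant against $\prod_k\la u^k_1,t^k\ra$, we find $\det(\la t^i,t^{b+1+j}\ra)=0$, that is, $\bigwedge^{b+1}T=0$.
\cqfd

{\bf Proof of Proposition \ref{wick}.} The formula is clear for $n=0$. We assume it for $n$ and prove it for $n+1$, where the Mukai vector is $v-p$.

Let $\eta(z)=\eta_0+\eta_1z+\eta_2z^2$ be the $\Lambda$-valued class on $S$ attached to $-\mathcal O_{\Delta_S}$ in the same way as $u$ is attached to $\cI$. Then
$$\eta_0=-p,\qquad \eta_1=-(\Delta_S-o\times S-S\times o),\qquad \eta_2=o\cdot(p-\mathbf 1).$$
The decomposition of the small diagonal of $S$ proved in \cite{BV} gives
\begin{equation}\label{BVrel}
\la\eta_1,\alpha\ra\la\eta_1,\beta\ra=\la\alpha,\beta\ra_2\;o,\qquad \eta_1\cdot o=0,
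\end{equation}
where $\la\,,\ra_2$ is the pairing of the components in $\h^2$. In particular $\la\eta_1,\eta_1\ra=22\,o$. On $S^{[n]}\times S$ we have $ch(\cI)=\sum(-1)^i\la\eta_i,u_j\ra$.

We use the following facts from \cite{EGL}, Sections 1 and 2. The nested Hilbert scheme is $\sigma:\mathbb P(\cI)\rightarrow S^{[n]}\times S$. It maps onto $S^{[n+1]}$ with degree $n+1$. The class $\ell=c_1(\mathcal O(1))$ satisfies $\sigma_*\ell^k=(-1)^kc_k(-\cI)$. The pull-backs of the two universal ideal sheaves differ by $\mathcal O(1)\otimes\mathcal O_{\Delta_S}$, so that the class $u$ of $S^{[n+1]}$ pulls back to $u+e^{\ell z}\eta$.

Put $\nabla=\sum\eta_i\partial_\xi^i$. If the $y_j$ are the virtual Chern roots of $\cI$, then
$$\sum_k\sigma_*(\ell^k)\,\xi^{-k-1}=\prod_j(\xi-y_j)^{-1}=\exp\big(-u(\nabla\log(\xi-y))\big),$$
the expansions being made at $\xi=\infty$. Denoting by ${\rm Res}$ the coefficient of $\xi^{-1}d\xi$, we obtain
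$$(n+1)\int_{S^{[n+1]}}f=\int_{S^{[n]}}f^\flat,\qquad
f^\flat(u)={\rm Res}\int_Sf(u+e^{\xi z}\eta)\,e^{-u(\nabla\log(\xi-y))}d\xi .$$
If $f$ is invariant, so is $f^\flat$, as one sees by translating $\xi$. By induction, it suffices to show that, for $f=e^{u(\varphi)}$,
\begin{equation}\label{goal}
[r^{2n}]\,\E_vf^\flat=-(n+1)\,[r^{2n+2}]\,\E_{v-p}f+\tau\,\Xi,
\end{equation}
where $\Xi$ is $e^{\la v-p,\varphi_0\ra}$ times a polynomial in $\varphi_1,\varphi_2,\ldots$ Indeed, $\Xi$ is then the generating series of a linear form. The series $\tau\,\Xi$ corresponds to its composition with $f\mapsto\frac{d}{da}f(e^{az}u)_{|a=0}$, which kills the invariant polynomials.

Put $\xi=r(\zeta+\zeta^{-1})$ with $\zeta$ near $\infty$. For $y=r(w+w^{-1})$ we have
$$\log(\xi-y)=\log(r\zeta)-\sum_{k\geq1}\frac{\zeta^{-k}}k\,(w^k+w^{-k}).$$
We apply (\ref{gauss}) to $\varphi-\nabla\log(\xi-y)$, and multiply by $\exp\sum\la\eta_i,\varphi^{(i)}(\xi)\ra$. The terms in $\hp_k\zeta^{-k}$ cancel, and we find
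$$\E_vf^\flat=\E_{v-p}f\cdot{\rm Res}\int_S\exp\Big(\sum_i\la\eta_i,\theta^{(i)}\ra+(11K_{12}-K_{11})\,o\Big)d\xi .$$
Here the derivatives are taken with respect to $\xi$,
$$\theta=\sum_{k\geq1}\hp_k\zeta^k-v\log(r\zeta),$$
and $K_{12}$, $K_{11}$ are the values of $\partial_{\xi_1}\partial_{\xi_2}$ and $\partial_{\xi_1}^2$ applied to $\log(1-1/\zeta_1\zeta_2)$, at $\zeta_1=\zeta_2=\zeta$. Their coefficients come from $\frac12\la\eta_1,\eta_1\ra=11\,o$ and $\la\eta_0,\eta_2\ra=-o$.

Put $\lambda=-\la p,\theta\ra$. By (\ref{BVrel}), the integral over $S$ equals
$$e^\lambda\Big(\frac12\la\theta',\theta'\ra_2+\la p-\mathbf 1,\theta''\ra+11K_{12}-K_{11}\Big).$$
We integrate the second term by parts, and use $\la\alpha,\alpha\ra=\la\alpha,\alpha\ra_2-2\la p,\alpha\ra\la\mathbf 1,\alpha\ra$. This replaces the first two terms by $\frac12\la\theta',\theta'\ra+\lambda'^2$. Now write $\zeta=e^s$, and denote $d/ds$ by a dot. We have $\dot\xi=2r\sinh s$ and
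$$\dot\xi^2K_{12}=-\frac1{4\sinh^2s},\qquad
\dot\xi^2K_{11}=-\frac1{4\sinh^2s}-\frac{\coth s\,(\coth s-1)}2 .$$
Hence $\E_vf^\flat=\E_{v-p}f\cdot{\rm Res}\,\omega$, where
$$\omega=\frac{e^\lambda}{2r\sinh s}\Big(\frac12\la\dot\theta,\dot\theta\ra+\dot\lambda^2-\frac2{\sinh^2s}+\frac{1-\coth s}2\Big)ds .$$
Note that $e^\lambda=(r\zeta)^{-1}\exp(-\sum_{k\geq1}\la p,\hp_k\ra\zeta^k)$. In each degree in $\varphi$, the form $\omega$ is rational in $\zeta$, and ${\rm Res}\,\omega$ is the sum of its residues at $\zeta=0,1,-1$.

At $\zeta=0$, the first factor of $\omega$ equals $-r^{-2}$, and the bracket equals $\frac12\la v,v\ra+1+1=n+1$. This gives the first term on the right of (\ref{goal}).

The residue at $\zeta=1$ is the value at $s=0$ of
$$\frac{e^\lambda}{2r}\Big(\frac12\la\dot\theta,\dot\theta\ra-\frac12\dot\lambda-\ddot\lambda+\frac32\Big).$$
Put $a_1=\sum k\hp_k$ and $a_2=\sum k^2\hp_k$. The product of this residue by $\E_{v-p}f$ is
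\begin{equation}\label{branch}
\frac{H}{2r^2}\Big(\frac12\la a_1,a_1\ra-\la v-\tfrac12p,a_1\ra+\la p,a_2\ra+n+1\Big),
\end{equation}
where
$$\log H=\la v-\tfrac12p,\hp_0\ra-\frac12\la p,\varphi(2r)\ra-\frac12\sum k\la\hp_k,\hp_k\ra .$$
The derivation $\delta=r\partial_r+2r\tau$ acts on $\varphi(r(w+w^{-1}))$ as $\frac{w+1}{w-1}\,w\partial_w$. Therefore
$$\delta\hp_j=j\hp_j+2\sum_{k>j}k\hp_k\quad(j\geq0),\qquad \delta\big(\varphi(2r)\big)=4a_2,$$
and so
$$\delta\log H=2\la v-\tfrac12p,a_1\ra-2\la p,a_2\ra-\la a_1,a_1\ra .$$
Thus (\ref{branch}) is equal to
$$\frac1{2r^2}\Big((n+1)H-\frac r2\,\partial_rH-r\,\tau H\Big).$$
In the coefficient of $r^{2n}$ the first two terms cancel, which leaves $-\frac12\tau\,[r^{2n+1}]H$. The residue at $\zeta=-1$ is obtained by changing $r$ into $-r$, and it contributes the same amount. This proves (\ref{goal}), with $\Xi=-[r^{2n+1}]H$.
\cqfd

\begin{rema}
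For $n=2$, the polynomial $ch_2=2\la v,u_2\ra-\la u_1,u_1\ra$ has mean $28r^2$ and variance $44r^4$. Proposition \ref{wick} gives back the known value $\int c_2^2=28^2+44=828$.
\end{rema}

\section{Case of the powers of the variety of lines}
Let $X$ be a smooth cubic fourfold with hyperplane class $H$, and let
$$F\stackrel{\pi}{\longleftarrow}P\stackrel{q}{\longrightarrow}X$$
be its universal line. We put $h=q^*H$, and we denote by $l,c$ the Chern classes of $\pi_*q^*\mathcal O_X(1)$, so that $h^2=lh-c$ on $P$. Let
$$\Delta_0=\Delta_X-\frac13\sum_{i=0}^4H^i\times H^{4-i}$$
be the primitive projector. We use the following results of Voisin (\cite{V}, last section).
\begin{enumerate}
\item[(a)] The product of $\Delta_0$ with the hyperplane class of either factor is zero.
\item[(b)] The class $l^3$ is a multiple of $lc$ in $CH^3(F)$. Hence so is the class $E=\frac13\pi_*h^4$ of the curve of lines through a point.
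\item[(c)] The Chern classes of $F$ are polynomials in $l$ and $c$. The class $\Delta_F$ is a polynomial in the incidence class $I=(\pi,\pi)_*(q,q)^*\Delta_X$ and the classes $l,c$ of the two factors.
\end{enumerate}

We keep the conventions of Section 1, but $\Lambda$ is now the motive $(X,\Delta_0)$ with its intersection form. The group $CH^2(X)$ injects into cohomology \cite{BS}. Its primitive part $N$ thus gives a decomposition $\Lambda=N\oplus T$. The cycle $\Delta_0$ defines a $\Lambda$-valued class $\alpha$ on $X$, and we put $u=\pi_*q^*\alpha$. By \cite{BD} and \cite{Z}, the cohomology of $T$ has dimension $b$, and $CH^1(F)$ is spanned by $l$ and the $\la u,\lambda\ra$, $\lambda\in N$. The class $I-\la u^1,u^2\ra$ is a polynomial in the classes $l,c$ of the two factors.

The role of Proposition \ref{wick} is played by the following statement. Its proof carries over to the class $u$ some computations made in \cite{V} for primitive divisors.

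\begin{prop}\label{fano}
For every polynomial $Q$ in $l$ and $c$, the series $\int_FQ\,e^{\la u,\varphi\ra}$ is a polynomial in $\la\varphi,\varphi\ra$, modulo rational equivalence.
\end{prop}

Let us first see that it implies the theorems.

\medskip
{\bf Proof of Theorem \ref{main}, 2) and of Theorem \ref{sharp} for $F$.} For $Z\in CH(F^m)$ and monomials $Q_1,\ldots,Q_m$ in $l$ and $c$, consider the series
\begin{equation}\label{momF}
\int_{F^m}Z\cdot\prod_kpr_k^*\big(Q_k\,e^{\la u,\varphi^k\ra}\big).
\end{equation}
By (c), $Z$ is zero as soon as all these series vanish.

Inserting a divisor $\la u,\lambda\ra$ in the series of Proposition \ref{fano} amounts to differentiating it in the direction $\lambda$. The result is a polynomial in $\la t,t\ra$ and the $N$-component of $\varphi$. Moreover $g_{11}^e\in\cD_e$, since it is the coefficient of $A_0^eB_1^e$ in $\Sigma(g)^e$. As in (\ref{series}), it follows that for $Z\in R(F^m)$ the series (\ref{momF}) has the form $\sum a\cdot\Phi_a(\la t^k,t^l\ra)$. Here the $a$ are independent polynomials in the $N$-components, and the $\Phi_a\in\cE_m$ involve only the variables $g^{kl}_{11}$.

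Assume that $[Z]=0$. If $m\leq2b+1$, Proposition \ref{linalg} gives $\Phi_a=0$, hence $Z=0$. If $\bigwedge^{b+1}T=0$, the second fundamental theorem gives $Z=0$ for every $m$. The converse in Theorem \ref{sharp} is proved exactly as in Section 1, with $\kappa=l^2$ and with $u$ in place of $u_1$.
\cqfd

{\bf Proof of Proposition \ref{fano}.} Write $q^*\alpha=hu+u'$, where $u'$ comes from $F$. By (a) we have $h\cdot q^*\alpha=0$, that is, $h(lu+u')-cu=0$. Together with (b), this gives
\begin{equation}\label{cu}
q^*\alpha=(h-l)u,\qquad cu=0,\qquad l^3u=0,\qquad Eu=0 .
\end{equation}
The class $q_*\pi^*l$ is a nonzero multiple of $[X]$, and
$$\int_Pl\cdot q^*\alpha^{\otimes3}=\int_Fl\cdot\pi_*\big((h-l)^3\big)\cdot u^{\otimes3}=0,$$
because $\pi_*((h-l)^3)$ is a combination of $l^2$ and $c$. So $\int_X\alpha^{\otimes3}=0$. Applying $\Delta_X=\Delta_0+\frac13\sum H^i\times H^{4-i}$ to $\alpha^{\otimes2}$ and using (a), we obtain
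$$\la\alpha,\varphi\ra\la\alpha,\psi\ra=\frac13\la\varphi,\psi\ra H^4 .$$
(This is the known multiplicativity of the Chow--K\"unneth decomposition of $X$; see \cite{FLV2}.) Applying $\pi_*q^*$, we get
\begin{equation}\label{lu}
l\,\la u,\varphi\ra\la u,\psi\ra=-\la\varphi,\psi\ra E .
\end{equation}

We now compute $\int_FQ\la u,\varphi\ra^k$ for $k\geq1$. By (\ref{cu}), we may assume that $Q=l^j$ with $j\leq2$. For $k=1$, the result is a cycle of codimension at most $1$ on $X$ which is fixed by $\Delta_0$, so it is zero. For $j\geq1$, (\ref{cu}) and (\ref{lu}) show that it is a multiple of $\la\varphi,\varphi\ra$ if $k=2$, and that it is zero if $k\geq3$.

There remains the case $Q=1$. The cycle $\int_Fu^{\otimes k}\in CH(X^k)$ is defined over the whole family of smooth cubics. For $k=4$, the Fujiki relation and \cite{BD} show that $\int_F\la u,\varphi\ra^4$ is cohomologous to a constant multiple of $\la\varphi,\varphi\ra^2$. By \cite{FLV2}, Theorem 2, a cycle on $X^4$ which is defined over the family and cohomologous to $0$ is rationally equivalent to $0$. This settles the case $k=4$.

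For $k\neq4$, we show that $\int_Fu^{\otimes k}=0$. By specialization, we may take $X$ very general. Let $\phi:F\dashrightarrow F$ be Voisin's map \cite{V2}. It has degree $16$, and a general line $\ell$ satisfies $2\ell+\phi(\ell)=X\cap\Pi$ for a plane $\Pi$. Let $\rho,\widetilde\phi:\widetilde F\rightarrow F$ be a resolution of $\phi$, with $\widetilde F$ smooth and $\rho$ birational.

Over the generic point of $\widetilde F$, the cycle $2\ell+\phi(\ell)-H^3$ is rationally equivalent to $0$. So $\widetilde\phi^*u+2\rho^*u$ is the image under $\Delta_0$ of a cycle coming from $CH^2(D\times X)$, where $D$ is a desingularization of a divisor of $\widetilde F$. As $X$ is very general, we have $CH^i(X_K)=\Q H^i$ for $i\leq2$ and every field $K\supset\C$, by \cite{BS}. By localization, every class in $CH^2(D\times X)$ is of the form $\sum Z_i\times H^i$, and is killed by $\Delta_0$. Thus $\widetilde\phi^*u=-2\rho^*u$, and
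$$16\int_Fu^{\otimes k}=\int_{\widetilde F}\widetilde\phi^*u^{\otimes k}=(-2)^k\int_Fu^{\otimes k}.$$
This gives the vanishing for $k\neq4$.
\cqfd

\end{document}
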